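\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\En}{\mathcal E}
\newcommand{\Vx}{\mathcal V}
\newcommand{\Ml}{\mathcal M}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rank}{rank}
\title{The Order of Vanishing of Integer Polynomials at One:\\
Beyond Siegel's Lemma and Schur's Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

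\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor $\sqrt{\log\log n}$, the largest order of
vanishing at $z=1$ of an integer polynomial of degree at most $n$ and
height at most $H$, when $H\ge n^\varepsilon$. With $h=\log(H+1)$ and
$X=n/h$ large, this order was known to lie between constant multiples of
$\sqrt{nh/\log X}$ and $\sqrt{nh}$. We show that it is $\sqrt{nh/\log X}$
times a factor between $c\sqrt{\log\log X}$ and $C_\varepsilon\log\log X$.
Hence neither classical bound is sharp. The lower bound holds at every
height. For coefficients in $\{-1,0,1\}$ it gives a zero of order
$c\sqrt{n\log\log n/\log n}$, which improves the 1932 bound of Bloch and
P\'olya. At this height we do not improve the worst-case upper bound
$O(\sqrt n)$, but we find the typical behavior: the number of moments
needed to identify a random subset of $\{0,\ldots,n\}$ is
$\sqrt{n/\log n}\,(\log\log n)^{\Theta(1)}$.

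Both bounds come from a cyclotomic recurrence hidden in the vanishing
moments. Integer determinants that are too small to be nonzero spread the
zero at $1$ to other roots of unity. The spreading is governed by an
electrical network on the squarefree integers up to a parameter $Q$, whose
effective conductance has order $\log Q/\log\log Q$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}
The \emph{height} of a polynomial $P(z)=\sum_{i=0}^na_iz^i$ is
$\max_i|a_i|$. The polynomial is divisible by $(z-1)^k$ exactly when its
first $k$ \emph{moments} vanish:
\begin{equation}\label{eq:moments}
  \sum_{i=0}^na_i\,i^j=0\qquad(0\le j<k).
\end{equation}
For positive integers $n$ and $H$, let $\mu(n,H)$ be the largest $k$ for
which \eqref{eq:moments} has a nonzero integer solution of height at most
$H$. Write
\[
  h=\log(H+1),\qquad X=n/h .
\]
When $X$ is bounded, powers of $z-1$ show that $\mu(n,H)$ has order $n$.
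The problem is to find its order when $X$ is large.

Bloch and P\'olya~\cite{BP32} proved in 1932, by the pigeonhole principle,
that $\mu(n,1)\ge c\sqrt{n/\log n}$. Bombieri and Vaaler~\cite{BV87}
treated general heights as a basic application of their form of Siegel's
lemma. Upper bounds go back to the inequalities of Schur~\cite{Schur33} and
Szeg\H{o}~\cite{Szego34}, which give $\mu(n,H)=O(\sqrt{n\log(nH)})$.
Borwein, Erd\'elyi, and K\'os~\cite{BEK99} removed the factor $n$ inside
the logarithm. Together these results say that
\begin{equation}\label{eq:classical}
  c\sqrt{\frac{nh}{\log X}}\le\mu(n,H)\le C\sqrt{nh}.
\end{equation}
As far as we know, neither side has been improved by more than a constant
factor. See \cite{Amoroso95,BM00} for related work, and Borwein's
book~\cite{Borwein02}, which lists the case $H=1$ among its open problems.
The upper bound in that case underlies the theorem of Krasikov and
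Roditty~\cite{KR97} on reconstructing a word from its subsequences.

The upper bound in \eqref{eq:classical} uses integrality only to say that
the first nonzero coefficient has modulus at least one. For real
polynomials with this property it is sharp~\cite{BEK99}, so any improvement
must be arithmetic. One arithmetic effect is well known: a zero of high
order at $1$ forces zeros at roots of unity of small prime
order~\cite{BV87,Amoroso95,Boyd97,BM00}. For the problem at hand, this has
led to better constants only.

\subsection{Main results}
Our first theorem identifies the correct power of $\log X$ in
\eqref{eq:classical} for all heights that are at least a fixed power of
$n$. It also shows that the lower bound in \eqref{eq:classical} is not
sharp at any height.

\begin{theorem}\label{thm:main}
  There are absolute constants $c,C,X_0>0$ such that the following hold
  whenever $X\ge X_0$.
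  \begin{enumerate}
    \item[(a)] For every $H\ge1$,
      \[
        \mu(n,H)\ge c\sqrt{\frac{nh}{\log X}}\;\sqrt{\log\log X}.
      \]
    \item[(b)] If $0<\varepsilon\le1$ and $H\ge n^\varepsilon$, then
      \[
        \mu(n,H)\le\frac C\varepsilon\sqrt{\frac{nh}{\log X}}\;\log\log X .
      \]
  \end{enumerate}
\end{theorem}

For example, \eqref{eq:classical} places $\mu(n,n)$ between constant
multiples of $\sqrt n$ and $\sqrt{n\log n}$. Theorem~\ref{thm:main} places
it between constant multiples of $\sqrt{n\log\log n}$ and
$\sqrt n\log\log n$.

Part (b) does not cover $H=1$. There we prove a corresponding bound for all
but a vanishing fraction of instances. Call a set $A\subseteq\{0,\ldots,n\}$
\emph{$k$-determined} if no other subset of $\{0,\ldots,n\}$ has the same
sums $\sum_{i\in A}i^j$ for $0\le j<k$. Every set is $k$-determined exactly
when $k>\mu(n,1)$.

\begin{theorem}\label{thm:typical}
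  There are absolute constants $c,C>0$ such that the following hold for all
  large $n$ and a uniformly random set $A\subseteq\{0,\ldots,n\}$.
  \begin{enumerate}
    \item[(a)] If $k\le c\sqrt{n/\log n}\,(\log\log n)^{1/2}$, then $A$ is
      $k$-determined with probability at most $2^{-n/2}$.
    \item[(b)] If $k\ge C\sqrt{n/\log n}\,(\log\log n)^{3/2}$, then $A$ is
      $k$-determined with probability at least $1-2^{-(\log n)^3}$.
  \end{enumerate}
\end{theorem}

The approach resembles the work of Sun and Wang~\cite{SW26} on the degree
of symmetric Boolean functions. They study vanishing moments with binomial
weights, for which earlier bounds rested on a single prime. They show that
the moments make certain integer Hankel determinants too small to be
nonzero. This produces a linear recurrence, whose arithmetic they then
exploit. We treat the unweighted moments
\eqref{eq:moments}, with different determinants; Section~\ref{sec:overview}
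explains the difference. Our use of Andr\'eief's identity, and of the pigeonhole
principle modulo a recurrence, parallels their Lemmas~4.3 and~5.1. None of
their results is assumed.

The weights in our network come from the identity
$\log q=\sum_{p\mid q}\log p$ for squarefree $q$. Closely related weights
occur in the quadratic form of Montgomery and Odlyzko~\cite{MO84} and in
recent work on primitive sets~\cite{ABL26}. We bound the conductance from
below by the standard method of random paths~\cite[Chapter~2]{LP16}.
Theorem~\ref{thm:typical}(b) also uses the canonical filtration of Stuhler
and Grayson~\cite{Stuhler76,Grayson84} and the reverse Minkowski theorem of
Regev and Stephens-Davidowitz~\cite{RS24}.

\subsection{Corollaries}
The problem has been posed in several other forms, and we record what our
bounds give for three of them.

\paragraph{Polynomials of height one.}
Borwein and Mossinghoff~\cite{BM00} study the least degree of a nonzero
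polynomial with coefficients in $\{-1,0,1\}$ that is divisible by
$(z-1)^k$. By \eqref{eq:classical}, it lies between $ck^2$ and
$Ck^2\log k$.

\begin{corollary}\label{cor:height-one}
  For all large $k$, some nonzero polynomial with coefficients in
  $\{-1,0,1\}$ and degree $O(k^2\log k/\log\log k)$ is divisible by
  $(z-1)^k$.
\end{corollary}
\begin{proof}
  Apply Theorem~\ref{thm:main}(a) with $H=1$ and
  $n=\lceil Ck^2\log k/\log\log k\rceil$, for a large constant $C$.
\end{proof}

\paragraph{Schur's inequality over the integers.}
For a nonzero integer multiple $P$ of $(z-1)^k$ of degree at most $n$, the
classical inequalities give $\log\max_{|z|=1}|P(z)|\ge ck^2/n$. We gain an
unbounded factor, with no assumption on the height.

\begin{corollary}\label{cor:schur}
  Let $P\in\Z[z]$ be a nonzero multiple of $(z-1)^k$ of degree at most $n$,
  where $k\ge1$. If $Y=n/k$ exceeds an absolute constant, then
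  \[
    \log\max_{|z|=1}|P(z)|\ge c\,\frac{k^2}n\cdot\frac{\log Y}{(\log\log Y)^2}.
  \]
\end{corollary}
\begin{proof}
  Use Theorem~\ref{thm:inequality} below with $Q=4C_1Y\log\log Y$. For large
  $Y$ we have $Q\ge Y$ and $\log\log Q\le2\log\log Y$. The term containing
  $n$ in \eqref{eq:inequality} is then at most $k/2$, so the other term is
  at least $k/2$.
\end{proof}

\paragraph{The Prouhet--Tarry--Escott problem.}
This problem asks for two distinct multisets of integers with equal power
sums of exponents $0,\ldots,k-1$; see~\cite{BI94}. Let $\delta(k)$ be the
least $n$ for which there is a solution inside $\{0,\ldots,n\}$ with at most
$k^4$ elements on each side. Any larger fixed exponent would serve equally
well. The bounds \eqref{eq:classical} give
$ck^2/\log k\le\delta(k)\le Ck^2$.

\begin{corollary}\label{cor:pte}
  For all large $k$,
  \[
    \frac{ck^2}{(\log\log k)^2}\le\delta(k)\le\frac{Ck^2}{\log\log k}.
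  \]
\end{corollary}
\begin{proof}
  Take $H=n=\lceil Ck^2/\log\log k\rceil$ in Theorem~\ref{thm:main}(a). The
  positive and negative coefficients of the resulting polynomial give two
  multisets, each of size at most $n(n+1)\le k^4$. Conversely, a solution
  with $n=\delta(k)$ gives a polynomial of modulus at most $2k^4$ on the
  unit circle. The bounds preceding the corollary show that $\log(n/k)$ has
  order $\log k$. Now apply Corollary~\ref{cor:schur}.
\end{proof}

\subsection{Open problems}
Two gaps remain. The bounds in Theorem~\ref{thm:main} differ by a factor
$\sqrt{\log\log X}$, and those in Theorem~\ref{thm:typical} by a factor
$\log\log n$. We expect the lower bounds to be correct. Our two estimates
for the conductance agree up to a constant, so a better estimate for the
network would not close this gap.

The larger gap is the worst case at height one, where we know only that
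\[
  c\sqrt{\frac{n\log\log n}{\log n}}\le\mu(n,1)\le C\sqrt n .
\]
Our upper bound sees a polynomial through the logarithm of its size on the
unit circle, and at height one this can still have order $\log n$. By
Theorem~\ref{thm:typical}(b), an order of vanishing near $\sqrt n$ could
come only from rare pairs of sets.

\subsection{Organization}
After a sketch in Section~\ref{sec:overview}, Section~\ref{sec:preliminaries}
lists the facts that we quote. Section~\ref{sec:network} estimates the
conductance of the network from both sides. Section~\ref{sec:forced} derives
the upper bound on the order of vanishing, and Section~\ref{sec:recurrence}
gives the construction. Section~\ref{sec:sublattices} extends the upper
bound from polynomials to lattices of polynomials. The two main theorems are
deduced in Section~\ref{sec:proofs}.

\section{Overview of the proof}\label{sec:overview}
The discussion here is heuristic and is not used in the proofs. Let $P$ be
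an integer polynomial of degree $n$ with a zero of order $k$ at $1$, and
suppose that $|P|\le e^b$ on the unit circle. There are four steps.
\begin{enumerate}
  \item \emph{The network} (Section~\ref{sec:network}). Resultants of
    cyclotomic polynomials define conductances between squarefree integers.
  \item \emph{Forced zeros} (Section~\ref{sec:forced}). The numbers of zeros
    of $P$ at roots of unity form an almost superharmonic function on this
    network.
  \item \emph{Imposed zeros} (Section~\ref{sec:recurrence}). Prescribing
    such zeros in advance improves the count in the pigeonhole argument.
  \item \emph{Lattices} (Section~\ref{sec:sublattices}). A sublattice of
    small determinant can replace the single polynomial $P$.
\end{enumerate}

\subsection{A hidden recurrence}
The zero at $1$ makes $P$ small on an arc of length about $k/n$. The Hankel
determinants of the coefficient sequence, treated as in
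\cite[Lemma~4.3]{SW26}, would need size about $b(n/k)^2$. They fit inside
the sequence only when $k^2$ exceeds a multiple of $nb$, which is already
excluded by Schur's inequality.

We use one determinant for each order $q$ instead. Let $c_\zeta$ be a Taylor
coefficient of $P$, of a fixed order, at a primitive $q$th root of unity
$\zeta$. The integer sequence $\sum_\zeta c_\zeta\zeta^i$ has Hankel
determinant $\pm\disc(\Phi_q)\prod_\zeta c_\zeta$ of size $\varphi(q)$. The
zeros of $P$ at roots of unity of orders $q/p$ and $qp$ make this
determinant divisible by a large power of the prime $p$. Cauchy's estimate
bounds its size, so the low Taylor coefficients must vanish.

Equation \eqref{eq:moments} says that the coefficient vector is orthogonal
to the solutions of the recurrence with characteristic polynomial
$(z-1)^k$. Integrality thus makes it orthogonal to the solutions of a much
longer recurrence, with characteristic polynomial $\prod_q\Phi_q^{m_q}$.

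\subsection{An exact balance}
Put $u(q)=\varphi(q)m_q$. Cauchy's estimate at radius $1/(qQ)$ gives,
roughly,
\[
  u(q)\log Q\ \gtrsim\ \sum_{p\mid q}u(q/p)\log p
  +\sum_{p\le Q/q}u(qp)\frac{\log p}{p-1}.
\]
The weights on the right add up to $\log q+\log(Q/q)=\log Q$. So $u(q)$
dominates an average of its neighbors, with almost no loss at each step.
This balance appears only when composite orders are included and both sums
are kept.

Sort the integers by the scale of their least prime factor, with scales
$Q^{1/2},Q^{1/4},\ldots$. The conductance between consecutive scales is
about $\log Q$, and there are about $\log\log Q$ scales in series. The
effective conductance is therefore about $\log Q/\log\log Q$.

\subsection{Parameters}
For the upper bound, the current leaving the vertex $1$ is compared with the
errors in Cauchy's estimate. This gives
\[
  k\,\frac{\log Q}{\log\log Q}\ \lesssim\ bQ+\frac{n\log Q}Q .
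\]
For the construction, we count residue classes modulo
$\prod_q\Phi_q^{m_q}$. The logarithm of their number is controlled by the
energy of $u$, which can be made about $k^2\log Q/\log\log Q$. The classical
count corresponds to $u$ supported at $1$, of energy $k^2\log Q$. In both
arguments $Q$ is $\sqrt X$ up to logarithmic factors.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Conventions}
Logarithms are to base $e$, the letter $p$ denotes a prime, $\varphi$ is
Euler's function, and $\T$ is the unit circle. The letters $c,C$ stand for
positive absolute constants, which are fixed only when they have a
subscript. A statement holds \emph{for large $Q$} if it holds whenever $Q$
exceeds an absolute constant. We identify a polynomial with its coefficient
vector, whose Euclidean norm is $\|P\|_2$. The recurring notation is
collected below.
\begin{center}
  \small
  \begin{tabular}{lll}
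    Symbol & Meaning & Defined in\\\hline
    $h$, $X$ & $\log(H+1)$ and $n/h$ & Section~\ref{sec:introduction}\\
    $L_r(W)$ & lattice spanned by $r$ shifts of $W$ & \eqref{eq:shift-lattice}\\
    $s(q)$ & correction in the discriminant & \eqref{eq:discriminant}\\
    $\Vx$, $\kappa$ & vertices and conductances & Definition~\ref{def:network}\\
    $d$, $\Delta$, $\En$ & degree, Laplacian and energy & Definition~\ref{def:network}\\
    $m_q$, $u(q)$ & multiplicity of $\Phi_q$, and $\varphi(q)m_q$ & Sections~\ref{sec:forced} and~\ref{sec:recurrence}\\
    $\Ml_N$ & lattice of multiples of $(z-1)^k$ & Section~\ref{sec:sublattices}
  \end{tabular}
\end{center}

\subsection{Lattices}
The determinant $\det L$ of a lattice is its covolume in its real span, and
$\det\{0\}=1$. For a nonzero $W\in\Z[z]$ and $r\ge1$, put
\begin{equation}\label{eq:shift-lattice}
  L_r(W)=\Z W+\Z zW+\cdots+\Z z^{r-1}W .
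\end{equation}
The following facts are needed only for Theorem~\ref{thm:typical}(b).
\begin{itemize}
  \item \emph{Minkowski's theorem.} A lattice $L$ of rank $r\ge1$ has a
    nonzero vector of norm at most $\sqrt r\,(\det L)^{1/r}$.
  \item \emph{Submodularity}~\cite{Stuhler76,Grayson84}. Sublattices $M,M'$
    of a lattice satisfy
    $\det(M\cap M')\det(M+M')\le\det M\det M'$.
  \item \emph{Andr\'eief's identity}~\cite{Forrester19}. With normalized Haar
    measure on $\T^r$,
    \begin{equation}\label{eq:andreief}
      (\det L_r(W))^2=\frac1{r!}\int_{\T^r}\prod_i|W(x_i)|^2
      \prod_{i<j}|x_i-x_j|^2\,dx .
    \end{equation}
  \item \emph{The reverse Minkowski theorem}~\cite{RS24}. There is an
    absolute constant $C_R$ such that, if $L$ has rank $r\ge1$ and all its
    sublattices have determinant at least one, then
    \begin{equation}\label{eq:reverse-minkowski}
      \sum_{v\in L\setminus\{0\}}\exp\bigl(-C_R(\log2r)^2\|v\|_2^2\bigr)\le\frac12 .
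    \end{equation}
\end{itemize}

\subsection{Cyclotomic polynomials and primes}
Let $\Phi_q$ be the $q$th cyclotomic polynomial. Its discriminant is given
by~\cite[Proposition~2.7]{Washington97}
\begin{equation}\label{eq:discriminant}
  \log|\disc\Phi_q|=\varphi(q)\bigl(\log q-s(q)\bigr),\qquad
  s(q)=\sum_{p\mid q}\frac{\log p}{p-1}.
\end{equation}
For squarefree $q<q'$ we have~\cite{Apostol70}
\begin{equation}\label{eq:resultant}
  |\Res(\Phi_q,\Phi_{q'})|=
  \begin{cases}
    p^{\varphi(q)}&\text{if $q'=qp$ for a prime $p$,}\\
    1&\text{otherwise.}
  \end{cases}
\end{equation}
About primes we need only Mertens's estimates. There is a constant $C_0$
with
\begin{equation}\label{eq:mertens}
  \Bigl|\sum_{p\le x}\frac{\log p}{p-1}-\log x\Bigr|\le C_0\qquad(x\ge1).
\end{equation}
Also, for $2\le x\le y$,
\begin{equation}\label{eq:mertens-product}
  \sum_{p\le x}\frac1p=\log\log x+O(1),\qquad
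  c\,\frac{\log x}{\log y}\le\prod_{x<p\le y}\Bigl(1-\frac1p\Bigr)
  \le C\,\frac{\log x}{\log y}.
\end{equation}

\section{The divisor network}\label{sec:network}

\subsection{Conductances and degrees}

\begin{definition}[Network at level $Q$]\label{def:network}
  For real $Q\ge2$, let $\Vx$ be the set of squarefree integers in $[1,Q]$.
  Whenever $q$ and $qp$ belong to $\Vx$, join them by an edge of conductance
  \[
    \kappa(q,qp)=\kappa(qp,q)=\frac{\log p}{\varphi(qp)} .
  \]
  Put $\kappa(q,q')=0$ for all other pairs. For $v:\Vx\to\R$, define
  \begin{gather*}
    d(q)=\varphi(q)\sum_{q'}\kappa(q,q'),\qquad
    \Delta v(q)=\sum_{q'}\kappa(q,q')\bigl(v(q')-v(q)\bigr),\\
    \En(v)=\sum_{q<q'}\kappa(q,q')\bigl(v(q)-v(q')\bigr)^2 .
  \end{gather*}
\end{definition}

The network is connected. Its conductances are chosen so that
\eqref{eq:resultant} reads
\begin{equation}\label{eq:resultant-network}
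  \log|\Res(\Phi_q,\Phi_{q'})|=\varphi(q)\varphi(q')\kappa(q,q')
  \qquad(q,q'\in\Vx,\ q\ne q').
\end{equation}
The operator $\Delta$ is symmetric, and
\begin{equation}\label{eq:energy-expansion}
  \En(v)=-\sum_qv(q)\Delta v(q)
  =\sum_q\frac{d(q)v(q)^2}{\varphi(q)}-2\sum_{q<q'}\kappa(q,q')v(q)v(q').
\end{equation}

\begin{lemma}[Balance]\label{lem:balance}
  For every $q\in\Vx$, we have $\log Q-C_0-s(q)\le d(q)\le\log Q+C_0$.
\end{lemma}
\begin{proof}
  Separating the neighbors $q/p$ from the neighbors $qp$ gives
  \[
    d(q)=\sum_{p\mid q}\log p+\sum_{p\le Q/q,\ p\nmid q}\frac{\log p}{p-1}.
  \]
  The first sum is $\log q$. In the second, the omitted primes contribute
  between $0$ and $s(q)$. Apply \eqref{eq:mertens} with $x=Q/q$.
\end{proof}

\subsection{A potential of small energy}

\begin{lemma}[Upper bound for the conductance]\label{lem:potential}
  For large $Q$, there is $w:\Vx\to[0,1]$ with $w(1)=1$ such that
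  \[
    \En(w)\le\frac{C\log Q}{\log\log Q},\qquad
    \sum_{q:\,w(q)>0}\frac1{\varphi(q)}\le C\sqrt{\log Q},
  \]
  and $s(q)\le1$ whenever $w(q)>0$.
\end{lemma}
\begin{proof}
  Put $J=\log\log Q$ and $y=\exp(\sqrt{\log Q})$. Let $\ell(q)$ be the least
  prime factor of $q$, with $\ell(1)=Q$, and set
  \[
    w(q)=\max\Bigl(0,\ \frac{2\log\log\ell(q)}J-1\Bigr).
  \]
  If $w(q)>0$, then every prime factor of $q$ exceeds $y$. So
  $s(q)\le(\log Q)/(y-1)\le1$. By \eqref{eq:mertens-product}, the sum of
  $1/\varphi(q)$ over these $q$ is at most
  $\prod_{y<p\le Q}(1-1/p)^{-1}\le C\sqrt{\log Q}$.

  The values $w(q)$ and $w(qp)$ can differ only when $p<\ell(q)$. Hence
  \begin{equation}\label{eq:potential-energy}
    \En(w)\le\frac4{J^2}\sum_{q\in\Vx}\frac1{\varphi(q)}
    \sum_{p\le\ell(q)}\frac{\log p}{p-1}
    \Bigl(\log\frac{\log\ell(q)}{\log p}\Bigr)^2 .
  \end{equation}
  Write $\ell=\ell(q)$, and split the inner sum into the ranges
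  $\ell^{2^{-j-1}}<p\le\ell^{2^{-j}}$ for $j\ge0$. A nonempty range has
  $\ell^{2^{-j}}\ge2$, so by \eqref{eq:mertens} it contributes at most
  $C(j+1)^22^{-j}\log\ell$. The inner sum is therefore at most $C\log\ell$.
  For each prime $\ell\le Q$,
  \[
    \sum_{q>1:\ \ell(q)=\ell}\frac1{\varphi(q)}
    \le\frac1{\ell-1}\prod_{\ell<p\le Q}\Bigl(1-\frac1p\Bigr)^{-1}
    \le\frac{C\log Q}{\ell\log\ell}.
  \]
  Including the term $q=1$, we find that \eqref{eq:potential-energy} is at
  most $CJ^{-2}(1+\sum_{p\le Q}1/p)\log Q\le C(\log Q)/J$.
\end{proof}

\subsection{A random path}

\begin{lemma}[Lower bound for the conductance]\label{lem:path}
  For large $Q$, every $v:\Vx\to\R$ with $v(1)=0$ and $v(q)=1$ for all even
  $q$ satisfies
  \[
    \En(v)\ge\frac{c\log Q}{\log\log Q}.
  \]
\end{lemma}
\begin{proof}
  Put $y=Q^{1/4}$. Select each odd prime $p\le y$ independently with
  probability $1/p$, and always select $2$. Starting from $1$, multiply by
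  the selected primes in decreasing order. This gives a path ending at an
  even integer $R$. By \eqref{eq:mertens}, the mean of $\log R$ is at most
  $\frac14\log Q+C_0$. So, for large $Q$, Markov's inequality gives $R\le Q$
  with probability at least $1/2$. On this event the path lies in the
  network, and $v$ changes by one along it.

  Let $f(q,p)$ be the probability that the path steps from $q$ to $qp$.
  Summing over the edges of the network and using Cauchy--Schwarz, we get
  \begin{equation}\label{eq:flow}
    \frac14\le\Bigl(\sum f(q,p)\,|v(qp)-v(q)|\Bigr)^2
    \le\En(v)\sum\frac{f(q,p)^2}{\kappa(q,qp)} .
  \end{equation}
  For $p\le y$, let $\pi_p$ be the product of $1-1/p'$ over the primes
  $p'\in(p,y]$. If $f(q,p)>0$, then $q$ is a product of such primes. The
  selected primes above $p$ have product $q$ with probability
  $\pi_p/\varphi(q)$. The prime $p$ is selected with probability at most
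  $1/(p-1)$. Consequently
  \[
    \frac{f(q,p)}{\kappa(q,qp)}\le\frac{\pi_p}{\log p}\le\frac C{\log y},
    \qquad\sum_qf(q,p)\le\frac1{p-1},
  \]
  where we used \eqref{eq:mertens-product}. The last sum in \eqref{eq:flow}
  is thus at most $C(\log\log y)/\log y$.
\end{proof}

\section{Forced zeros at roots of unity}\label{sec:forced}

\subsection{The theorem}
All our upper bounds follow from one inequality with a free parameter.

\begin{theorem}[Order of vanishing]\label{thm:inequality}
  There is an absolute constant $C_1$ such that the following holds for
  large $Q$. If $P\in\Z[z]$ is a nonzero multiple of $(z-1)^k$ of degree at
  most $n$, and $|P|\le e^b$ on $\T$, then
  \begin{equation}\label{eq:inequality}
    k\le C_1\,\frac{\log\log Q}{\log Q}\Bigl(bQ+\frac{n\log Q}Q\Bigr).
  \end{equation}
\end{theorem}

Fix such a $P$. Parseval's identity shows that $b\ge0$. For $q\in\Vx$, let
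$m_q\ge0$ be the multiplicity of $\Phi_q$ in $P$, and put
$u(q)=\varphi(q)m_q$. Thus $u(1)\ge k$.

\subsection{One inequality at each vertex}

\begin{lemma}[Forced zeros]\label{lem:forced}
  For every $q\in\Vx$,
  \begin{equation}\label{eq:forced}
    \Delta u(q)+\frac{\log2}{\varphi(q)}\,u(q)\le b+n\rho_q,
    \qquad\text{where}\quad\rho_q=\frac{2e^{C_0+2s(q)}}{qQ}.
  \end{equation}
\end{lemma}
\begin{proof}
  Write $P=G\prod_{q'\in\Vx}\Phi_{q'}^{m_{q'}}$, where $G\in\Z[z]$ is not
  divisible by any $\Phi_{q'}$ with $q'\in\Vx$. At a primitive $q$th root of
  unity $\zeta$, the first nonzero Taylor coefficient of $P$ is
  \[
    c_\zeta=\frac{P^{(m_q)}(\zeta)}{m_q!}
    =G(\zeta)\,\Phi_q'(\zeta)^{m_q}\prod_{q'\ne q}\Phi_{q'}(\zeta)^{m_{q'}} .
  \]
  Multiply over the $\varphi(q)$ choices of $\zeta$. The product of the
  $G(\zeta)$ is a nonzero integer. So \eqref{eq:discriminant} and
  \eqref{eq:resultant-network} give
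  \begin{equation}\label{eq:arithmetic-side}
    \frac1{\varphi(q)}\sum_\zeta\log|c_\zeta|
    \ge m_q\bigl(\log q-s(q)\bigr)+\sum_{q'}\kappa(q,q')u(q').
  \end{equation}
  The maximum principle, applied to $P$ and to $z^nP(1/z)$, gives
  $|P(z)|\le e^b\max(1,|z|)^n$ on $\C$. Cauchy's estimate on the circle
  $|z-\zeta|=\rho_q$ therefore yields
  \begin{equation}\label{eq:analytic-side}
    \log|c_\zeta|\le b+n\rho_q-m_q\log\rho_q .
  \end{equation}
  Comparing \eqref{eq:arithmetic-side} with \eqref{eq:analytic-side}, we
  obtain
  \[
    \sum_{q'}\kappa(q,q')u(q')\le b+n\rho_q+m_q\bigl(s(q)-\log(q\rho_q)\bigr).
  \]
  By the choice of $\rho_q$ and Lemma~\ref{lem:balance},
  \[
    s(q)-\log(q\rho_q)=\log Q-C_0-s(q)-\log2\le d(q)-\log2 .
  \]
  Since $m_qd(q)=u(q)\sum_{q'}\kappa(q,q')$, this proves \eqref{eq:forced}.
\end{proof}

\subsection{Summing against a harmonic function}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
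  Let $\psi$ minimize $\En$ among the functions that equal $0$ at $1$ and
  equal $1$ at every even vertex. Truncation does not increase the energy,
  so we may take $0\le\psi\le1$. We evaluate $\Delta\psi$ at the three kinds
  of vertex.
  \begin{itemize}
    \item If $q>1$ is odd, then $\Delta\psi(q)=0$ by minimality.
    \item If $q$ is even, its only odd neighbor is $q/2$. Hence
      $\Delta\psi(q)\ge-(\log2)/\varphi(q)$.
    \item Applying \eqref{eq:energy-expansion} to $1-\psi$ gives
      $\En(\psi)=\sum_q(1-\psi(q))\Delta\psi(q)=\Delta\psi(1)$.
  \end{itemize}
  Multiply \eqref{eq:forced} by $\psi(q)$ and sum over $\Vx$. Since $\Delta$
  is symmetric and $u\ge0$, the left side becomes
  \[
    \sum_qu(q)\Bigl(\Delta\psi(q)+\frac{\log2}{\varphi(q)}\,\psi(q)\Bigr)
    \ge u(1)\Delta\psi(1)\ge k\,\En(\psi).
  \]
  The right side is at most $bQ+n\sum_q\rho_q$. As
  $e^{2s(p)}=1+O((\log p)/p)$, we have
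  \[
    \sum_{q\in\Vx}\rho_q\le\frac CQ\prod_{p\le Q}\Bigl(1+\frac{e^{2s(p)}}p\Bigr)
    \le\frac{C\log Q}Q .
  \]
  Lemma~\ref{lem:path} bounds $\En(\psi)$ from below, and
  \eqref{eq:inequality} follows.
\end{proof}

\section{A recurrence with few residue classes}\label{sec:recurrence}
We now choose the multiplicities $m_q$ ourselves. The aim is a multiple $V$
of $(z-1)^k$ modulo which the polynomials with small coefficients fall into
few classes.

\subsection{Residue classes and determinants}

\begin{lemma}[Counting classes]\label{lem:classes}
  Let $V\in\Z[z]$ be monic of degree $D$, where $1\le D<N$, and put
  $L=L_{N-D}(V)$.
  \begin{enumerate}
    \item[(a)] The polynomials of degree below $N$ with coefficients in
      $\{0,\ldots,H\}$ lie in at most $((H+1)\sqrt N)^D\det L$ residue
      classes modulo $V$.
    \item[(b)] Suppose that the distinct roots $\zeta$ of $V$ lie on $\T$ and
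      have multiplicities $m_\zeta$. Then
      \[
        (\det L)^2\le\prod_\zeta\Bigl(\frac{e^3N}{m_\zeta}\Bigr)^{m_\zeta^2}
        \prod_{\zeta\ne\zeta'}|\zeta-\zeta'|^{-m_\zeta m_{\zeta'}},
      \]
      where the last product is over ordered pairs.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $\Pi$ be the orthogonal projection of $\R^N$ onto $L^\perp$. The
  polynomials $1,\ldots,z^{D-1}$ and $V,\ldots,z^{N-D-1}V$ together form a
  basis of $\Z^N$. So $\Pi(\Z^N)$ is a lattice with basis
  $\Pi(1),\ldots,\Pi(z^{D-1})$ and determinant $1/\det L$.

  (a) Two elements of $\Z^N$ are congruent modulo $V$ exactly when they have
  the same projection. Translate the half-open parallelepiped spanned by the
  projected basis to each projection of a point of $\{0,\ldots,H\}^N$.  Distinct translates are disjoint, and all lie in $\Pi([0,H+1]^N)$. This
  set fits in a $D$-dimensional cube of side $(H+1)\sqrt N$. Compare
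  volumes.

  (b) Let $B$ be the $D\times N$ matrix that sends a polynomial to its Taylor
  coefficients of orders $j<m_\zeta$ at the roots $\zeta$. Its entries are
  $\binom ij\zeta^{i-j}$, and its kernel is the complex span of $L$. Its
  first $D$ columns form a confluent Vandermonde matrix $B_0$, with
  \[
    |\det B_0|^2=\prod_{\zeta\ne\zeta'}|\zeta-\zeta'|^{m_\zeta m_{\zeta'}} .
  \]
  We have $B=B\Pi$. In an orthonormal basis of $L^\perp$, the restriction of
  $B$ has determinant of modulus $\sqrt{\det BB^*}$. Hence
  $|\det B_0|=\sqrt{\det BB^*}/\det L$.

  It remains to bound $\det BB^*$. Put $m=m_\zeta$. Since $m^j/j!\le e^m$ and
  $m\le e^m$, the row $(\zeta,j)$ has squared norm at most
  \[
    \frac{N^{2j+1}}{(j!)^2}\le\Bigl(\frac Nm\Bigr)^{2j+1}e^{3m}.
  \]
  The product of these bounds over $0\le j<m$ is $(e^3N/m)^{m^2}$. Apply
  Hadamard's inequality.
\end{proof}

The determinant formula in (b) is the one used in Siegel's lemma by Bombieri
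and Vaaler~\cite{BV87}. Our gain comes from the choice of $V$, which makes
the Vandermonde factor cancel most of the first product.

\subsection{The determinant as an energy}

\begin{lemma}[A small determinant]\label{lem:small-determinant}
  For large $Q$ and all integers $k\ge1$ and $N\ge2kQ$, there is a monic
  multiple $V\in\Z[z]$ of $(z-1)^k$, of degree $D\le kQ$, such that
  \begin{equation}\label{eq:small-determinant}
    \log\det L_{N-D}(V)\le C\Bigl(\frac{k^2\log Q}{\log\log Q}+Q^2\log Q
    +k^2\sqrt{\log Q}\,\log\frac N{kQ}\Bigr).
  \end{equation}
\end{lemma}
\begin{proof}
  With $w$ as in Lemma~\ref{lem:potential}, put
  \[
    m_q=\Bigl\lfloor\frac{kw(q)}{\varphi(q)}\Bigr\rfloor,\qquad
    u(q)=\varphi(q)m_q,\qquad V=\prod_{q\in\Vx}\Phi_q^{m_q}.
  \]
  Then $m_1=k$ and $0\le u\le k$, so $D=\sum_qu(q)\le kQ$. Sums over a single
  vertex $q$ below are restricted to $m_q>0$ when they contain a logarithm
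  of $m_q$ or $u(q)$. Group the roots in Lemma~\ref{lem:classes}(b) by their
  orders. Equations \eqref{eq:discriminant} and \eqref{eq:resultant-network}
  give
  \[
    2\log\det L_{N-D}(V)\le\sum_q\frac{u(q)^2}{\varphi(q)}
    \Bigl(\log\frac{e^3N}{qm_q}+s(q)\Bigr)
    -2\sum_{q<q'}\kappa(q,q')u(q)u(q').
  \]
  Use \eqref{eq:energy-expansion} for the last sum, Lemma~\ref{lem:balance}
  for $d(q)$, and $qm_q\ge u(q)$. The result is
  \begin{equation}\label{eq:determinant-energy}
    2\log\det L_{N-D}(V)\le\En(u)+\sum_q\frac{u(q)^2}{\varphi(q)}
    \Bigl(\log\frac N{kQ}+\log\frac k{u(q)}+2s(q)+C_0+3\Bigr).
  \end{equation}
  Here $u(q)^2\log(k/u(q))\le k^2$ and $\log(N/(kQ))\ge\log2$. By
  Lemma~\ref{lem:potential}, the sum in \eqref{eq:determinant-energy} is at
  most $Ck^2\sqrt{\log Q}\,\log(N/(kQ))$.

  The rounding error $v=kw-u$ satisfies $0\le v(q)<\varphi(q)$. So
  Lemma~\ref{lem:balance} gives
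  \[
    \En(v)\le2\sum_q\frac{d(q)v(q)^2}{\varphi(q)}\le CQ^2\log Q .
  \]
  Finally $\En(u)\le2k^2\En(w)+2\En(v)$, and Lemma~\ref{lem:potential} bounds
  $\En(w)$.
\end{proof}

\subsection{The choice of parameters}

\begin{proposition}[Few classes]\label{prop:few-classes}
  There is an absolute constant $\eta>0$ such that the following holds when
  $X$ exceeds an absolute constant. Put
  \[
    k=\Bigl\lceil\eta\sqrt{\frac{nh\log\log X}{\log X}}\,\Bigr\rceil .
  \]
  The polynomials of degree at most $n$ with coefficients in
  $\{0,\ldots,H\}$ lie in at most $e^{nh/2}$ residue classes modulo
  $(z-1)^k$.
\end{proposition}
\begin{proof}
  Put $N=n+1$, $\lambda=\log X$ and $Q=\sqrt X/\lambda$. We first fix
  $\eta\le1/2$ and then take $X$ large in terms of $\eta$. Since
  $\sqrt{nh}=h\sqrt X$ and $h\ge\log2$, the number inside the ceiling is at
  least one. So $k$ is at most twice that number, and
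  \begin{equation}\label{eq:parameter-range}
    \frac N{\lambda^2}\le kQ\le\frac{n\sqrt{\log\lambda}}{\lambda^{3/2}}
    \le\frac N2 .
  \end{equation}
  Let $V$ and $D$ be given by Lemma~\ref{lem:small-determinant}. We have
  $\lambda/3\le\log Q\le\lambda/2$. The three terms in
  \eqref{eq:small-determinant} are therefore bounded by absolute multiples of
  \[
    \eta^2nh,\qquad\frac X\lambda\le\frac{3nh}\lambda,\qquad
    \frac{(\log\lambda)^2}{\sqrt\lambda}\,nh,
  \]
  respectively. For a small absolute $\eta$ and large $X$, this gives
  $\log\det L_{N-D}(V)\le nh/4$.

  Next, $\log N\le\log2+\lambda+\log h\le2h\lambda$. By
  \eqref{eq:parameter-range},
  \[
    D\log\bigl((H+1)\sqrt N\bigr)\le2h\lambda\,kQ
    \le2nh\sqrt{\frac{\log\lambda}\lambda}\le\frac{nh}4 .
  \]
  Lemma~\ref{lem:classes}(a) now allows at most $e^{nh/2}$ classes modulo
  $V$. There are no more classes modulo its divisor $(z-1)^k$.
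\end{proof}

\section{Sublattices of small determinant}\label{sec:sublattices}
Fix $k\ge1$, and let $\Ml_N$ be the lattice of integer multiples of
$(z-1)^k$ of degree below $N$. This section shows that, in
Theorem~\ref{thm:inequality}, the size of one polynomial can be replaced by
the normalized determinant of any sublattice.

\begin{proposition}[Sublattices]\label{prop:sublattices}
  The following holds for large $Q$. If $n\ge1$, $\theta\ge1$, and a nonzero
  sublattice $M\subseteq\Ml_{n+1}$ has $\det M\le e^{\theta\rank M}$, then
  \[
    k\le C\,\frac{\log\log Q}{\log Q}\Bigl(\theta Q+\frac{n\log Q}Q\Bigr).
  \]
\end{proposition}

Minkowski's theorem applied directly to $M$ would replace $\theta$ by
$\theta+O(\log n)$, which is too much for our purpose. We avoid this loss by
passing to the shifts of a single polynomial and then taking high powers.

\subsection{Reduction to one recurrence}

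\begin{lemma}[Shifts of one polynomial]\label{lem:one-polynomial}
  Under the hypotheses of Proposition~\ref{prop:sublattices}, there are
  integers $N\le4n+4$ and $r\ge N/2$, and a nonzero multiple $W\in\Z[z]$ of
  $(z-1)^k$, such that $\deg W+r\le N$ and $\det L_r(W)\le e^{\theta r}$.
\end{lemma}
\begin{proof}
  For a lattice $K$ of integer polynomials, put
  $\sigma(K)=\log\det K-\theta\rank K$. Since $(\det K)^2$ is a positive
  integer, $\sigma$ attains a minimum on the sublattices of $\Ml_N$. Let
  $M_N$ be a minimizer that is maximal under inclusion. Then
  $\sigma(M_N)\le\sigma(\{0\})=0$. Moreover, $M_N$ contains every integer
  polynomial in its rational span, since adding one would lower the
  determinant.

  Suppose that $K$ minimizes $\sigma$ among the sublattices of some lattice
  contained in $\Ml_N$. Submodularity gives
  \[
    \sigma(K+M_N)\le\sigma(M_N)+\sigma(K)-\sigma(K\cap M_N)\le\sigma(M_N),
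  \]
  so $K\subseteq M_N$ by maximality. Both $\Ml_N$ and its isometric copy
  $z\Ml_N$ lie in $\Ml_{N+1}$. Therefore
  \begin{equation}\label{eq:nested}
    M_N+zM_N\subseteq M_{N+1}.
  \end{equation}
  Also $M_{n+1}\ne\{0\}$: either the minimum of $\sigma$ is negative, or the
  given lattice $M$ is a minimizer.

  Put $r_N=\rank M_N$. By \eqref{eq:nested}, $r_{N+1}\ge r_N+1$ and
  $r_N\ge N-n$ for all $N\ge n+1$. If $r_{N+1}\ge r_N+2$ held throughout
  $2n+2\le N<4n+4$, we would have $r_{4n+4}>4n+4$. So $r_{N+1}=r_N+1$ for
  some $N$ in this range. Fix this $N$ and put $r=r_N\ge N/2$.

  Let $U$ be the rational span of $M_N$, and let $U_j$ consist of the
  $f\in U$ with $zf,\ldots,z^jf\in U$, so that $U_0=U$. By
  \eqref{eq:nested}, $\dim(U+zU)=r+1$. Thus $U_1$ has codimension one in
  $U_0$. For $j\ge1$, multiplication by $z$ embeds $U_j/U_{j+1}$ in
  $U_{j-1}/U_j$. Hence $U_{r-1}\ne\{0\}$. Choose $W\in U_{r-1}$ with coprime
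  integer coefficients. Then $W,\ldots,z^{r-1}W$ is a basis of $U$, and
  Gauss's lemma gives $M_N=U\cap\Z[z]=L_r(W)$.
\end{proof}

\subsection{Powers}

\begin{lemma}[Determinants of powers]\label{lem:powers}
  Let $W\in\Z[z]$ be nonzero, with $r\ge1$ and $\deg W+r\le N\le2r$. For
  every integer $t\ge2$,
  \[
    \frac{\log\det L_{tr}(W^t)}{tr}
    \le t\Bigl(\frac{\log\det L_r(W)}r+2\Bigr)+\frac{\log N}2 .
  \]
\end{lemma}
\begin{proof}
  Define
  \[
    Z_r(W)=\max_{x\in\T^r}\ \prod_i|W(x_i)|\prod_{i<j}|x_i-x_j| .
  \]
  The product is the modulus of $\det(x_i^jW(x_i))$, with $0\le j<r$. This
  matrix factors as the $r\times N$ matrix $(x_i^l)$ times the matrix of
  coefficients of $W,\ldots,z^{r-1}W$. Cauchy--Binet, Cauchy--Schwarz and
  Hadamard's inequality give the right half of
  \begin{equation}\label{eq:fekete}
    \det L_r(W)\le Z_r(W)\le N^{r/2}\det L_r(W).
  \end{equation}
  The left half follows from \eqref{eq:andreief}, and holds for every
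  nonzero polynomial and every number of shifts.

  Take $tr$ points that attain $Z_{tr}(W^t)$. They are distinct, and $W$
  vanishes at none of them. Divide them into $r$ blocks of $t$ consecutive
  points around $\T$. Averaging the definition of $Z_r(W)$ over all choices
  of one point from each block gives
  \[
    t\sum_x\log|W(x)|+\sum_{\{x,x'\}\text{ in different blocks}}\log|x-x'|
    \le t^2\log Z_r(W).
  \]
  The blocks lie on disjoint arcs, whose lengths add up to at most $2\pi$. By
  concavity of the logarithm, the pairs within blocks contribute at most
  $\binom t2r\log(2\pi/r)$ to $\log Z_{tr}(W^t)$. With \eqref{eq:fekete}, we
  conclude that
  \[
    \log\det L_{tr}(W^t)\le t^2\log\det L_r(W)
    +\binom t2r\log\frac{2\pi N}r+\frac{tr}2\log N .
  \]
  Divide by $tr$, and use $\log(2\pi N/r)\le\log(4\pi)<4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sublattices}]
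  Take $W$, $r$ and $N$ from Lemma~\ref{lem:one-polynomial}. Every element of
  $L_{tr}(W^t)$ has degree below $tN$ and is divisible by $(z-1)^{tk}$. By
  Minkowski's theorem and Lemma~\ref{lem:powers}, some nonzero element $P$
  satisfies
  \[
    \max_\T|P|\le\sqrt{tN}\,\|P\|_2\le tN^{3/2}e^{t(\theta+2)} .
  \]
  Apply Theorem~\ref{thm:inequality} to $P$, divide by $t$, and let
  $t\to\infty$. This gives
  \[
    k\le C_1\frac{\log\log Q}{\log Q}\Bigl((\theta+2)Q+\frac{N\log Q}Q\Bigr).
  \]
  It remains to note that $\theta+2\le3\theta$ and $N\le8n$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{The worst case}
Let $k$ be as in Proposition~\ref{prop:few-classes}. There are
$(H+1)^{n+1}>e^{nh/2}$ polynomials of degree at most $n$ with coefficients
in $\{0,\ldots,H\}$. Two of them are therefore congruent modulo $(z-1)^k$.
Their difference is nonzero and has height at most $H$. This proves
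Theorem~\ref{thm:main}(a).

For part (b), the assumption $H\ge n^\varepsilon$ gives
$n+1\le(H+1)^{1/\varepsilon}$. A polynomial of degree at most $n$ and height
at most $H$ is thus bounded on $\T$ by $(n+1)H\le e^{2h/\varepsilon}$. Apply
Theorem~\ref{thm:inequality} with $b=2h/\varepsilon$ and
$Q=\sqrt{X\log X}$. For large $X$ we have
$\frac12\log X\le\log Q\le\log X$, and so
\[
  bQ+\frac{n\log Q}Q\le\frac3\varepsilon\sqrt{nh\log X}.
\]
Substituting in \eqref{eq:inequality} proves Theorem~\ref{thm:main}(b).
\qed

\subsection{The typical case}
Identify a set $A$ with the polynomial $P_A=\sum_{i\in A}z^i$. It is
$k$-determined exactly when no other set has the same residue modulo
$(z-1)^k$. For $k$ as in Theorem~\ref{thm:typical}(a),
Proposition~\ref{prop:few-classes} with $H=1$ shows that there are at most
$2^{n/2}$ residues. So at most $2^{n/2}$ of the $2^{n+1}$ sets are
$k$-determined, which proves part (a).

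For part (b), we may assume that $k\le n$, since otherwise every set is
$k$-determined. Put $\theta=3\log\log n$ and $Q=\sqrt{n\log n/\theta}$. The
bound in Proposition~\ref{prop:sublattices} is then
$O(\sqrt{n/\log n}\,(\log\log n)^{3/2})$. If the constant in
Theorem~\ref{thm:typical}(b) is large enough, $k$ exceeds this bound. Hence
every sublattice of $e^{-\theta}\Ml_{n+1}$ has determinant at least one. By
\eqref{eq:reverse-minkowski},
\[
  \sum_{P\in\Ml_{n+1}\setminus\{0\}}e^{-\beta\|P\|_2^2}\le\frac12,
  \qquad\beta=\frac{C_R(\log(2n+2))^2}{(\log n)^6}.
\]
For large $n$ we have $\beta(\log n)^3\le\log2$. Raising the inequality to
the power $(\log n)^3\ge1$ therefore gives
\[
  \sum_{P\in\Ml_{n+1}\setminus\{0\}}2^{-\|P\|_2^2}\le2^{-(\log n)^3}.
\]
If $A$ is not $k$-determined, then $P_A+P$ has all its coefficients in
$\{0,1\}$ for some nonzero $P\in\Ml_{n+1}$. For a fixed $P$, this event has
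probability $2^{-\|P\|_2^2}$ if $P$ has height one, and probability zero
otherwise. A union bound proves Theorem~\ref{thm:typical}(b). \qed

\medskip
\emph{Effectivity.} All constants can be computed from those in Mertens's
estimates and the reverse Minkowski theorem. The polynomial $V$ of
Lemma~\ref{lem:small-determinant} is explicit, but its multiple of small
height is obtained by the pigeonhole principle. The gain
$\sqrt{\log\log X}$ is asymptotic, and we claim no improvement of the
numerical records in~\cite{BM00}.

\section*{Disclosure of AI tools}
\addcontentsline{toc}{section}{Disclosure of AI tools}
The results and the text were produced by Claude, an AI model developed by
Anthropic. The proofs have not been refereed or formally verified.

\end{document}
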